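\documentclass[a4paper,12pt,oneside]{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{{\bf R}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cH}{{\cal H}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Neutral directions, initial condition sensitivity and complete hyperbolicity of hard discs in a box}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a gas of $N\geq 2$ hard discs in a convex polygon, with arbitrary masses and radii, is completely hyperbolic: along almost every orbit all the Lyapunov exponents transversal to the flow are nonzero. In particular the energy surface is the union of at most countably many ergodic components of positive measure. For balls in a convex polytope of any dimension, we prove that almost every orbit is completely hyperbolic unless the gas splits into clusters that sweep disjoint regions. The proof treats the directions of weak sensitivity as polygonal billiards sitting inside the gas.
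\end{abstract}

\section{Introduction}

Nearby orbits of a dynamical system may separate quickly in some directions and slowly in others. In \cite{G} Galatolo measures this by two indicators, of maximal and of minimal sensitivity, and uses them to bound from above and from below the information needed to describe an orbit. His theory is aimed at \emph{weak chaos}, where the separation is slower than exponential. It leads to a concrete question: in which mechanical systems does slow separation occur on a set of positive measure?

A single disc bouncing in a polygon is a standard example of weak chaos, since orbits with the same sequence of collisions separate at most linearly. With two or more discs, the collisions between them produce exponential separation in some directions. The difficulty concerns the minimal sensitivity: there may remain \emph{neutral} directions, in which the gas still behaves like a polygonal billiard. The gas is called \emph{completely hyperbolic} when, for almost every orbit, the direction of the flow is the only one with zero Lyapunov exponent. This is the first step in the known approaches to the Boltzmann--Sinai ergodic hypothesis.

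For balls on a flat torus the problem is solved. After the work of Sinai \cite{Si} and of Sinai and Chernov \cite{SC}, complete hyperbolicity was proved by Sim\'anyi and Sz\'asz \cite{SS} for almost all masses and by Sim\'anyi \cite{S2} for all masses. The proof of ergodicity was completed in \cite{S3}.

Much less is known for a gas enclosed by walls. Ergodicity is known for two balls in a rectangular box \cite{S1}, for two discs in some integrable polygons \cite{BT}, and for special tables that keep each ball in its own cell \cite{BLPS}. Recently Smirnov \cite{Sm} showed that in a rectangular box, when the collision graph is connected, the energy generates all the first integrals that are polynomial in the momenta. To our knowledge, complete hyperbolicity was open for three discs in a square, and for two discs in a general convex polygon.

We prove the following (Theorems \ref{main1} and \ref{main2}).

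\begin{quote}
\emph{Every gas of $N\geq 2$ hard discs in a convex polygon is completely hyperbolic.}

\emph{In any dimension, almost every orbit of a gas of hard balls in a convex polytope is completely hyperbolic, unless the balls split into groups that sweep disjoint regions of the container.}
\end{quote}

\noindent There is no assumption on masses, radii or density. We do not prove that there is only one ergodic component. In dimension three or more we exclude the splitting only in a few cases.

The idea is as follows. The velocity and a neutral vector span a plane, which the dynamics folds without bending it. If neutral vectors exist on a set of positive measure, we obtain a measured family of flat surfaces. An energy inequality on these surfaces shows that one can slide along them for ever without losing neutrality. But if two touching balls slide together they must meet a wall or a third ball, and there neutrality is lost.

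Neutral vectors and the idea of sliding along them are classical in this subject \cite{SC,KSS,SS}. The energy inequality (Lemma \ref{energy}) is a version of the one in OpenAI's proof that irrational triangular billiards are ergodic \cite{O}, which builds on Forni and Moll \cite{FM} and on the Fourier analysis of Guillemin and Kazhdan \cite{GK}. The use of long segments that stay clear of the singularities also comes from \cite{O}. What is new here is the application of these tools along the neutral leaves of a partially hyperbolic system, where no transverse invariant measure is given, and the analysis of the corners. An analogous statement in a smooth setting, that flat geodesics are negligible on nonpositively curved surfaces of higher genus, was recently proved in \cite{RRW}.

In section 2 we describe the gas and recall how neutral vectors govern its sensitivity. In section 3 we construct the flat leaves. In section 4 we prove that the natural measure is invariant under translations along them. In section 5 we show what this implies at a collision. In section 6 we state and prove the main theorems.

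\section{Hard balls and neutral vectors}

Let $D\subset\R^d$, $d\geq2$, be a compact convex polytope, and consider $N\geq2$ balls with positive masses $m_i$ and radii $r_i$. A configuration is a vector $q=(x_1,\dots,x_N)\in\R^{Nd}$ of centres. We use the scalar product $\ip{y}{y'}=\sum m_i\,y_i\cdot y_i'$.

A \emph{contact} $\sigma$ is either a pair of balls $\{i,j\}$ or a pair $(i,F)$, where $F$ is a facet of $D$. Each contact forbids a convex set $C_\sigma\subset\R^{Nd}$: the cylinder $|x_i-x_j|\leq r_i+r_j$, or a half-space. The \emph{gap} $g_\sigma$ is the signed distance from $\partial C_\sigma$, positive outside. It is a convex function, and $n_\sigma=\nabla g_\sigma$ is a unit vector.

Let $P_\sigma$ be the orthogonal projection onto the span of the values of $n_\sigma$. Then $g_\sigma$ and $n_\sigma$ depend only on $P_\sigma q$. For a wall $P_\sigma$ has rank one. For $\sigma=\{i,j\}$ it has rank $d$, and $P_\sigma y=0$ if and only if $y_i=y_j$. A contact $\sigma'\neq\sigma$ is \emph{adjacent} to $\sigma=\{i,j\}$ if it involves $i$ or $j$. In this case $|P_\sigma n_{\sigma'}|$ is a positive constant.

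The configuration space is $Q=\{q: g_\sigma(q)\geq0\ \mbox{for all }\sigma\}$. We suppose that its interior is not empty; it need not be connected. The gas is the unit speed billiard flow in $Q$. At a collision of type $\sigma$ the velocity undergoes the reflection
$$Ry=y-2\ip{y}{n_\sigma}n_\sigma ,$$
which commutes with $P_\sigma$. The flow preserves the normalized Liouville measure $\mu$ on the points $z=(q,v)\in Q\times S^{Nd-1}$.

Almost every orbit is \emph{nonsingular}: it is defined for all times and has finitely many collisions in bounded time, each transversal and involving only one contact. Along almost every orbit we also have $v_i\neq0$ and $v_i\neq v_j$ at all times. We only consider such orbits.

\begin{definition}
Transport $w\in\R^{Nd}$ along the orbit of $z=(q,v)$, applying to it the same reflections as to $v$. We call $w$ \emph{neutral} if at every collision $P_\sigma w$ is a multiple of $P_\sigma v$. The neutral vectors form a linear space $\cN(z)$ that contains $v$. The space $\cN_T(z)$ is defined in the same way, using only the collisions at times $|t|\leq T$.
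\end{definition}

Thus $w$ is neutral when an infinitesimal displacement of the positions by $w$ never changes the velocities.

\begin{definition}
The \emph{clusters} of an orbit are the connected components of the graph on $\{1,\dots,N\}$ that joins two balls if they ever collide. The \emph{region swept} by a cluster is the union, over all times, of its open balls.
\end{definition}

The only result on hyperbolicity that we need is the following standard criterion. Its first assertion is due to Sinai and Chernov \cite{SC}, and is an instance of Wojtkowski's cone theorem \cite{W}. The second follows from the theory of Katok and Strelcyn \cite{KS}; see also \cite{SS}.

\begin{proposition}\label{criterion}
At almost every $z$ with $\cN(z)=\R v$ the flow has $Nd-1$ positive and $Nd-1$ negative Lyapunov exponents. Up to a null set, the set of these points is the union of at most countably many ergodic components, each of positive measure and positive entropy.
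\end{proposition}

We shall also need some volume estimates.

\begin{lemma}\label{volume}
For distinct contacts $\sigma,\sigma'$ we have $\mu\{g_\sigma\leq\epsilon\}=O(\epsilon)$ and $\mu\{g_\sigma,g_{\sigma'}\leq\epsilon\}=O(\epsilon^2)$. If $\sigma=\{i,j\}$, $\sigma'$ is adjacent to $\sigma$ and $\sigma''$ is a third contact, then
$$\mu\{g_\sigma,g_{\sigma'},g_{\sigma''}\leq\epsilon\}=o(\epsilon^2).$$
\end{lemma}

{\em Proof.} The normals $n_\sigma$ and $n_{\sigma'}$ are linearly independent, except for one ball and two parallel facets. In that case the sum of the two gaps is a positive constant. This gives the first two estimates.

For the third, by the coarea formula it is enough to see that $\{g_{\sigma''}=0\}$ is a null subset of the manifold $\{g_\sigma=g_{\sigma'}=0\}$. Say that $\sigma'$ involves $j$. If $\sigma''$ involves a ball that appears neither in $\sigma$ nor in $\sigma'$, move that ball. Otherwise, if $\sigma''$ involves a ball other than $j$, move its centre on the contact sphere around $x_j$. This sphere meets a hyperplane, or a sphere with a different centre, in a null set. In the remaining case $\sigma''=(j,F)$, and we translate together the balls of $\sigma$ and $\sigma'$, keeping $g_{\sigma'}=0$. $\Box$

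\section{Flat leaves}

A \emph{state} is a triple $e=(q,v,w)$, where $q\in Q$ and $v,w$ are orthonormal. We write $V$ for the plane spanned by $v$ and $w$. If exactly one gap vanishes at $q$, we identify $(q,v,w)$ with $(q,Rv,Rw)$. Let $S_\theta$ rotate the frame $(v,w)$ by the angle $\theta$ inside $V$.

\begin{definition}
A state is \emph{$\epsilon$-regular} if at most one contact has $g_\sigma(q)<\epsilon$, and for that contact $\dim P_\sigma V\leq1$. It is \emph{regular} if this holds for some $\epsilon>0$.

For $a\in\R^2$, the state $T_ae$ is obtained by following for unit time the billiard path with velocity $u=a_1v+a_2w$, reflecting $v$ and $w$ at each collision. It is defined only if there are finitely many reflections and all the states on the path are regular.
\end{definition}

The partial map $T_a$ is injective, with inverse $T_{-a}$. Moreover $T_a=(T_{a/k})^k$, and $S_\theta T_a=T_{a'}S_\theta$, where $a'$ is $a$ rotated by $-\theta$. By the \emph{orbit} of $e$ we mean $t\mapsto T_{(t,0)}e$.

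\begin{lemma}\label{flat}
If $e$ is $\epsilon$-regular and $|a|+|b|<\epsilon$, then $T_ae$ is $(\epsilon-|a|)$-regular and $T_bT_ae=T_{a+b}e$.

If $a$ is arbitrary, $T_{sa}e$ is $\epsilon$-regular for $0\leq s\leq1$, and $|b|<\epsilon$, then $T_aT_be=T_bT_ae=T_{a+b}e$.
\end{lemma}

{\em Proof.} Only one set $C_\sigma$ can be reached within distance $\epsilon$. If the plane $q+V$ does not enter its interior, the reflections do not change the frame and there is nothing to prove. Otherwise the plane meets $C_\sigma$ in a strip or a half-plane, because $P_\sigma V$ is a line. On the edge nearest to $q$, which we call the \emph{hinge}, $P_\sigma$ is constant, and hence so is $n_\sigma$.

So $a\mapsto T_ae$ parametrizes a disc folded along the hinge by one fixed reflection. By convexity the folded part does not enter $C_\sigma$ again, and the reflection preserves $\dim P_\sigma V$. This proves the first assertion. The second follows by dividing the path into small steps. $\Box$

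\medskip

Let $\Sigma=\{z:\dim\cN(z)\geq2\}$, and suppose until section 6 that $\mu(\Sigma)>0$. We define a finite measure $\lambda$ on states: choose $z$ according to $\mu|_\Sigma$, and then $w$ uniformly on the unit sphere of $\cN(z)\cap v^\perp$. By the definition of neutral vector, $T_{(t,0)}$ is defined $\lambda$-almost everywhere and preserves $\lambda$. The projection of $\lambda$ to the points $z$ is at most $\mu$.

Most orbits lie in a flat strip whose width is comparable to the inverse of its length.

\begin{lemma}\label{strip}
For $\tau>0$ and small $\epsilon$, the set of states whose orbit is not $\epsilon$-regular at some time $|t|\leq\tau$ has $\lambda$-measure $O(\tau\epsilon+\epsilon)$.
\end{lemma}

{\em Proof.} We discard three sets of orbits.

(i) Some gap is less than $\epsilon$ at time $\tau$ or $-\tau$. These have measure $O(\epsilon)$.

(ii) At some time in $[-\tau,\tau]$ two gaps are less than $\epsilon$. Then they stay less than $2\epsilon$ for a time $\epsilon$. By Lemma \ref{volume} and the invariance of $\mu$, these orbits have measure $O(\tau\epsilon+\epsilon^2)$.

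(iii) For some pair of balls $\sigma$, the orbit meets the hypersurface $\{0<g_\sigma<\epsilon,\ \ip{v}{n_\sigma}=0\}$ during $[-\tau,\tau]$. This hypersurface has area $O(\epsilon)$, so these orbits have measure $O(\tau\epsilon)$.

On a remaining orbit, suppose that $g_\sigma<\epsilon$ at some time, where $\sigma$ is a pair of balls. (For a wall, $\dim P_\sigma V\leq1$ is automatic.) By (i), the maximal time interval on which $g_\sigma<\epsilon$ lies inside $[-\tau,\tau]$. By (ii) it contains no collision of another type. By (iii) the minimum of $g_\sigma$ on it is a collision. There $\dim P_\sigma V=1$, because $w$ is neutral, and so the same is true on the whole interval. $\Box$

\medskip

The measure $\lambda$ is singular, but it is absolutely continuous along the leaves.

\begin{lemma}\label{ac}
The measure $\lambda$ is a countable sum of measures, each absolutely continuous with respect to the volume of a smooth manifold of states with $q$ in the interior of $Q$. The vector fields generating $T_a$ and $S_\theta$ are tangent to these manifolds.
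\end{lemma}

{\em Proof.} Let $T$ be an integer. Near a point whose orbit is nonsingular on $[-T,T]$, with no collision at the times $0,\pm T$, the space $\cN_T(z)$ is the kernel of a matrix depending analytically on $z$. So the open sets $O_{T,k}$ on which $\dim\cN_T$ is locally equal to $k$ cover almost everything. The states with $z\in O_{T,k}$ and $w\in\cN_T(z)$ form a smooth manifold $M_{T,k}$. Since $\cN(z)=\cN_T(z)$ for large $T$, the measure $\lambda$ is a countable sum of measures that are absolutely continuous on the $M_{T,k}$.

If $e\in M_{T,k}$, its orbit on $[-T,T]$ is $\epsilon$-regular for some $\epsilon>0$. By Lemma \ref{flat}, the orbit of $S_\theta T_ae$ is regular on $[-T,T]$ for small $a$ and $\theta$. This says that the second vector of $S_\theta T_ae$ belongs to the corresponding space $\cN_T$. As $O_{T,k}$ is open, $S_\theta T_ae\in M_{T,k}$. $\Box$

\section{Invariance along the leaves}

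We want to prove that every $T_a$ preserves $\lambda$. Since no invariant reference measure is given, we work with square roots of measures.

Let $\cH$ be the Hilbert space of the expressions $\phi\sqrt m$, where $m$ is a finite Borel measure on states and $\phi\in L^2(m)$ is complex valued. Here $\phi\sqrt m$ is identified with $\phi\sqrt{dm/dm'}\sqrt{m'}$ whenever $m\ll m'$. Bounded Borel functions act on $\cH$ by multiplication, and we say that $f$ is \emph{carried} by $E$ if $1_Ef=f$.

By push-forward, $S_\theta$ acts unitarily on $\cH$, and $T_a$ acts as a partial isometry with adjoint $T_{-a}$. The part of a vector lying where $T_a$ is undefined is discarded. Put
$$\cH_0=\{f\in\cH:\ \|T_af-f\|+\|S_\theta f-f\|\to0\ \mbox{ as }(a,\theta)\to0\},\qquad h=\sqrt\lambda .$$
The space $\cH_0$ is closed and invariant under $S_\theta$. By Lemma \ref{ac} it contains $\phi h$ for every bounded Borel function $\phi$. By Lemma \ref{flat}, if $f\in\cH_0$ is carried by $\epsilon$-regular states and $|b|<\epsilon$, then $T_bf\in\cH_0$.

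Every $f\in\cH_0$ has an orthogonal Fourier expansion $f=\sum_{m\in{\bf Z}}f_m$, with $S_\theta f_m=e^{im\theta}f_m$. We set
$$|f|_1=\limsup_{t\to0}\frac{\|T_{(t,0)}f-f\|}{|t|},\qquad |f|_2=\limsup_{s\to0}\frac{\|T_{(0,s)}f-f\|}{|s|}.$$

\begin{lemma}\label{energy}
Let $f\in\cH_0$ be carried by $\epsilon$-regular states for some $\epsilon>0$, with $|f|_1$ and $|f|_2$ finite. Then for every $m\in{\bf Z}$ and every $a\in\R^2$,
$$\|T_af_m-f_m\|^2\leq4|a|^2\,|f|_1\,|f|_2 .$$
\end{lemma}

{\em Proof.} Replace $f$ by $\int\kappa(b)T_bf\,db$, where $\kappa$ is a smooth probability density supported near $0$. This does not increase $|f|_1$ or $|f|_2$, and it changes $f$ as little as we wish. So we may suppose that $a\mapsto T_af$ is smooth near $0$. The same then holds for each $f_m$. Let $X$ and $Y$ denote the two partial derivatives at $a=0$.

Let $g$ be one of the $f_m$. For small $a,b$, the product $\ip{T_ag}{T_bg}$ depends only on $a-b$. Hence
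$$\ip{T_{(t,0)}g-g}{T_{(0,s)}g-g}=\ip{T_{(0,-s)}g-g}{T_{(-t,0)}g-g}.$$
Dividing by $ts$ and passing to the limit, we see that $\ip{Xg}{Yg}$ is real. So, with $\eta_\pm=(X\pm iY)/2$, we can define
$$c_m=\|\eta_+f_m\|^2=\|\eta_-f_m\|^2=\tfrac14\big(\|Xf_m\|^2+\|Yf_m\|^2\big).$$

The commutation rule between $S_\theta$ and $T_a$ gives $S_\theta\eta_\pm=e^{\pm i\theta}\eta_\pm S_\theta$. Therefore
$$(Xf)_{m+1}=\eta_+f_m+\eta_-f_{m+2},\qquad (iYf)_{m+1}=\eta_+f_m-\eta_-f_{m+2},$$
and
$$c_m-c_{m+2}=\mbox{Re}\,\ip{(Xf)_{m+1}}{(iYf)_{m+1}}.$$
Now $\sum c_m=\|\eta_+f\|^2$ is finite, so $c_m\to0$. Summing over $m,m+2,\dots$ we obtain $c_m\leq\|Xf\|\,\|Yf\|$.

Finally, $T_a=(T_{a/k})^k$ and $T_{a/k}$ is a contraction. Thus
$$\|T_af_m-f_m\|\leq\lim_{k\to\infty}k\,\|T_{a/k}f_m-f_m\|=\|a_1Xf_m+a_2Yf_m\|\leq2|a|\sqrt{c_m}.\quad\Box$$

\begin{proposition}\label{invariance}
For every $a\in\R^2$, the map $T_a$ is defined $\lambda$-almost everywhere and preserves $\lambda$.
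\end{proposition}

{\em Proof.} It is enough to find vectors $f$ as in Lemma \ref{energy} with $f\to h$ and $|f|_1|f|_2\to0$. Then $T_ah_m=h_m$ for all $m$, and so $T_ah=h$, which is the statement.

Fix a small $\delta>0$ and let $L$ be large. For a state $e$, let $\rho(e)$ be the supremum of the $r\in(0,1]$ such that the orbit of $e$ is defined and $(r/L)$-regular for $|t|\leq rL$. Put $\rho(e)=0$ if there is no such $r$. Lemma \ref{flat} gives, wherever the maps are defined,
\begin{equation}\label{lip}
|\rho\circ T_{(t,0)}-\rho|\leq|t|/L,\qquad|\rho\circ T_{(0,s)}-\rho|\leq L|s|.
\end{equation}
Lemma \ref{strip} gives
\begin{equation}\label{small}
\lambda\{\rho<r\}\leq C(r^2+r/L).
\end{equation}

\emph{The cut-off.} Let $\chi$ be $0$ where $\rho\leq\delta^2$, $1$ where $\rho\geq\delta$, and $\log(\rho/\delta^2)/\log(1/\delta)$ in between. Put
$$\gamma=\frac{2}{\rho\log(1/\delta)}\;1_{\{\delta^2/2\leq\rho\leq2\delta\}}.$$
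By (\ref{lip}), for small $t$ and $s$,
\begin{equation}\label{cut}
|\chi\circ T_{(-t,0)}-\chi|\leq\gamma|t|/L,\qquad|\chi\circ T_{(0,-s)}-\chi|\leq\gamma L|s|,
\end{equation}
where a composition is set to $0$ if it is undefined. Summing (\ref{small}) over dyadic values of $r$, we get
\begin{equation}\label{cap}
\limsup_{L\to\infty}\|\gamma h\|^2\leq C/\log(1/\delta).
\end{equation}

\emph{The smoothing.} Let $\kappa$ be a smooth probability density supported in $|s|<\delta^2/(4L)$, with $\int|\kappa'|\leq CL/\delta^2$. Put
$$k=\int\kappa(s)\,T_{(0,s)}h\,ds,\qquad f=\chi k,\qquad\omega=\sup_{|s|\leq\delta^2/L}\|T_{(0,s)}h-h\|.$$
Then $\|k-h\|\leq\omega$, and $\omega\to0$ as $L\to\infty$ because $h\in\cH_0$.

The vector $f$ is carried by $G=\{\rho>\delta^2/2\}$, whose states are $\delta^2/(2L)$-regular. It belongs to $\cH_0$, because
$$\chi\,T_{(0,s)}h=T_{(0,s)}\big((\chi\circ T_{(0,s)})h\big)$$
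and the inner vector lies in $\cH_0$ and is carried by $G$.

\emph{The estimates.} On $G$ the small translations compose as in the plane, and $T_{(t,0)}h=h$. So for small $t$ and $s$ we have $1_GT_{(t,0)}k=1_Gk$ and
$$1_G(T_{(0,s)}k-k)=1_G\int\big(\kappa(s'-s)-\kappa(s')\big)(T_{(0,s')}h-h)\,ds'.$$
Together with (\ref{cut}) this gives
$$|f|_1\leq\|\gamma k\|/L,\qquad|f|_2\leq L\|\gamma k\|+CL\omega/\delta^2 .$$
Since $\|\gamma k\|\leq\|\gamma h\|+\omega\sup\gamma$, it follows from (\ref{cap}) and (\ref{small}) that
$$\limsup_{L\to\infty}|f|_1|f|_2\leq C/\log(1/\delta),\qquad\limsup_{L\to\infty}\|f-h\|\leq C\delta .$$
We conclude by letting $\delta\to0$. $\Box$

\section{Corners and neutral vectors}

We first show that a leaf cannot cross transversally a corner where two balls touch and one of them has a second contact. Let $\sigma=\{i,j\}$, let $\sigma'$ be adjacent to $\sigma$, and put
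$$\Delta(e)=\ip{v}{n_\sigma}\ip{w}{n_{\sigma'}}-\ip{w}{n_\sigma}\ip{v}{n_{\sigma'}}.$$
This is the Jacobian of $(g_\sigma,g_{\sigma'})$ along the leaf.

\begin{lemma}\label{corner}
As $\delta\to0$, $\displaystyle\int_{\{g_\sigma,\,g_{\sigma'}\leq\delta\}}|\Delta|\,d\lambda=o(\delta^2)$.
\end{lemma}

{\em Proof.} By Lemma \ref{volume} it is enough to show, for each $\eta>0$, that the states with $g_\sigma,g_{\sigma'}\leq\delta$ and $|\Delta|\geq\eta$ have measure $o(\delta^2)$. In this proof the constants depend on $\eta$, and $K$ is a large one.

We discard the states with a third gap at most $K\delta$. They have measure $o(\delta^2)$ by Lemma \ref{volume}. We also discard those with
\begin{equation}\label{par}
|P_\sigma v\wedge P_\sigma n_{\sigma'}(q)|\leq\sqrt\delta .
\end{equation}
Since $P_\sigma$ has rank $d\geq2$ and $|P_\sigma n_{\sigma'}|$ is a positive constant, (\ref{par}) holds for a uniformly small fraction of the velocities. So these states have measure $o(\delta^2)$ too. Finally, by Proposition \ref{invariance} we may suppose that $q$ is interior and that $T_bT_ae$ is defined for all rational $a,b$. We claim that for small $\delta$ no state is left.

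Let $e$ be a remaining state. There is $u\in V$ with $|u|\leq2/\eta$, $\ip{u}{n_\sigma}=-1$ and $\ip{u}{n_{\sigma'}}=1$. The path from $q$ with velocity $u$ collides with $\sigma$ within time $2\delta$, before any other collision, and so do the nearby paths. Among them there is one defining $T_ae$ with $a$ rational. Its states are regular, so $\dim P_\sigma V=1$.

In the same way, the paths with velocity near $-u$ collide first with $\sigma'$. Choose a rational $a$ for which the path stops just after this collision. Let $n'=n_{\sigma'}(q)+O(\delta)$ be the normal at the collision and $R'$ the reflection. The state $e'=T_ae$ has plane $R'V$. Its gaps $g_\sigma,g_{\sigma'}$ are $O(\delta)$, and the other gaps are at least $K\delta/2$. Since $R'$ changes the sign of $\ip{\cdot}{n'}$ and adds a multiple of it to $\ip{\cdot}{n_\sigma}$, we have $\Delta(e')=-\Delta(e)+O(\delta)$. The previous argument applies to $e'$ and gives $\dim P_\sigma R'V=1$.

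The functionals $\ip{\cdot}{n_\sigma(q)}$ and $\ip{\cdot}{n'}$ are independent on $V$, and the kernel of the first is $V\cap\ker P_\sigma$. So there are $y_1,y_2\in V$ with
$$\ip{y_1}{n'}=0,\quad P_\sigma y_1\neq0,\qquad P_\sigma y_2=0,\quad\ip{y_2}{n'}\neq0 .$$
Then $P_\sigma R'y_1=P_\sigma y_1$ and $P_\sigma R'y_2=-2\ip{y_2}{n'}P_\sigma n'$. These two vectors are parallel, so $P_\sigma n'$ belongs to the line $P_\sigma V$, which contains $P_\sigma v$. Hence the left side of (\ref{par}) is $O(\delta)$, a contradiction. $\Box$

\medskip

At a collision of two balls, neutrality only says that $w_i-w_j$ is a multiple of $v_i-v_j$. The walls force much more.

\begin{proposition}\label{hinge}
For $\lambda$-almost every state, at every collision of two balls $i,j$ along its orbit there is $\alpha\in\R$ such that
\begin{equation}\label{star}
w_i=\alpha v_i,\qquad w_j=\alpha v_j .
\end{equation}
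\end{proposition}

{\em Proof.} At a collision of type $\sigma=\{i,j\}$, let $u^0$ be a unit vector in $V\cap\ker P_\sigma$. It is the direction of the hinge, it is fixed by the reflection, and $u^0_i=u^0_j$. Relation (\ref{star}) says that $u^0_i=0$.

Suppose that the statement is false. Then for some $\sigma=\{i,j\}$ and some $\eta>0$, a set of states of positive measure has a collision of type $\sigma$ at which $|u^0_i|\geq\eta$, $|\ip{v}{n_\sigma}|\geq\eta$, and all other gaps are at least $\eta$. Let $A_\delta$ be the set of states that have such a collision within time $\delta$. By the invariance of $\lambda$, there is $c>0$ such that $\lambda(A_\delta)\geq c\delta$ for small $\delta$.

Consider the pairs $(e,a)$, where $a\in\R^2$ is a unit vector, with the product of $\lambda$ and arc length. Write $u=a_1v+a_2w$. By Proposition \ref{invariance}, the flow $(e,a)\mapsto(T_{sa}e,a)$ is defined almost everywhere and preserves this measure. The set
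$$B_\delta=\{(e,a):\ e\in A_\delta,\ |u-u^0|\leq\delta\}$$
has measure at least $c\delta^2$.

Follow a pair in $B_\delta$ until its first collision adjacent to $\sigma$. Up to that time the balls $i,j$ move freely, except for at most one collision with each other. Their centre of mass moves in a straight line with speed at least $\eta/2$. Since $D$ is bounded, the adjacent collision occurs within a time $s_0$ that does not depend on $\delta$. Until then $|P_\sigma u|\leq\delta$, and so for small $\delta$
\begin{equation}\label{zone}
g_\sigma\leq(1+s_0)\delta,\qquad|\ip{u}{n_\sigma}|\leq\delta,\qquad|\ip{v}{n_\sigma}|\geq\eta/2 .
\end{equation}

Let $Z_{\sigma'}$ be the set of pairs that satisfy (\ref{zone}) and $g_{\sigma'}\leq\delta$. Along our path some adjacent gap $g_{\sigma'}$ goes from a value larger than $\delta$ to $0$, and its derivative is $\ip{u}{n_{\sigma'}}$. Hence
$$\sum_{\sigma'}\int_0^{s_0}1_{Z_{\sigma'}}\,|\ip{u}{n_{\sigma'}}|\,ds\geq\delta ,$$
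where the sum is over the contacts adjacent to $\sigma$. Integrating over $B_\delta$ and using the invariance of the measure, we obtain
\begin{equation}\label{lower}
s_0\sum_{\sigma'}\int_{Z_{\sigma'}}|\ip{u}{n_{\sigma'}}|\,d\lambda\,da\geq c\delta^3 .
\end{equation}

On the other hand, for a given $e$ the directions $a$ allowed by (\ref{zone}) have total length $O(\delta)$. Computing $\Delta$ in an orthonormal basis of $V$ that starts with $u$, we find $|\ip{u}{n_{\sigma'}}|\leq C(|\Delta|+\delta)$ on $Z_{\sigma'}$. By Lemmas \ref{corner} and \ref{volume}, the left side of (\ref{lower}) is $o(\delta^3)$. This is a contradiction. $\Box$

\section{Initial condition sensitivity of the gas}

We can now describe the neutral space of almost every orbit. For a cluster $C$, let $v_C$ be the vector that agrees with $v$ on the balls of $C$ and vanishes on the others.

\begin{theorem}\label{main1}
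Consider $N\geq2$ hard balls with arbitrary masses and radii in a convex polytope of dimension $d\geq2$. For $\mu$-almost every $z$ the following hold.

(a) The space $\cN(z)$ is the direct sum of the lines $\R v_C$, one for each cluster with at least two balls, and of the coordinate spaces $\R^d$ of the balls that form a cluster by themselves. In particular, if there is only one cluster, all the Lyapunov exponents transversal to the flow are nonzero.

(b) The regions swept by different clusters are disjoint.

(c) If the radii are equal, every cluster has at least two balls.
\end{theorem}

{\em Proof.} The vectors listed in (a) are neutral. So if $z\notin\Sigma$ there is only one cluster and all the assertions hold, by Proposition \ref{criterion}. We may therefore suppose that $\mu(\Sigma)>0$ and $z\in\Sigma$.

(a) Relation (\ref{star}) is linear in $w$ and holds for $w=v$. By Proposition \ref{hinge}, for almost every $z$ it holds for all $w\in\cN(z)$. A relation $w_i=\alpha v_i$ is preserved by the reflections at the walls, and it determines $\alpha$ because $v_i\neq0$. So $\alpha$ is the same at consecutive collisions of a ball with other balls. Hence $w=\alpha_Cv$ on each cluster $C$ with at least two balls. This proves (a).

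(b) For $y\in\cN(z)$, define a configuration $q[y]$ by letting the clusters evolve without seeing each other. A cluster with at least two balls is placed where it is at time $\alpha_C(y)$. A single ball $i$ follows for unit time its billiard path with initial velocity $y_i$. We claim that $q[y]\in Q$ for a dense set of $y\in\cN(z)$.

Take a $\lambda$-typical state $e=(q,v,w)$. Then the numbers $\alpha_C(w)$ are distinct, and $w_i$ is not parallel to $v_i$ for the single balls. By Proposition \ref{invariance}, $T_ae$ is defined for almost every $a$. Moreover, for all rational $a'$, the state $T_{a'}e$ is defined, has distinct velocities, and satisfies Proposition \ref{hinge}.

Suppose that the path defining $T_ae$ has a transversal collision between balls $i,j$ of different clusters. Consider the first one, and let $(v',w')$ be the incoming frame. By Lemma \ref{flat} there are states $T_{a'}e$, with $a'$ rational and frame $(v',w')$, arbitrarily near the hinge of this collision. As $v'_i\neq v'_j$, the vector $v'$ is transversal to the hinge, and the orbits of these states cross it. So $(v',w')$ satisfies (\ref{star}).

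But up to this collision the clusters have evolved separately. Thus $w'_i=\alpha_C(w)v'_i\neq\alpha v'_i$ for every $\alpha\neq\alpha_C(w)$ if $i$ lies in a cluster $C$ with at least two balls, while $w'_i$ is not parallel to $v'_i$ if $i$ is single. The same holds for $j$. This contradicts (\ref{star}).

Hence the position of $T_ae$ is $q[a_1v+a_2w]$, and it belongs to $Q$. For almost every $z$, the vectors $a_1v+a_2w$ obtained in this way are dense in $\cN(z)$, which proves the claim.

The map $y\mapsto q[y]$ is continuous at each $y=\sum_Ct_Cv_C$, because the orbit of $z$ is nonsingular. So $q[y]\in Q$ for all choices of the times $t_C$. This says that a cluster at any time does not overlap another cluster at any other time, which is (b).

(c) Suppose that ball $i$ is single, and let $j\neq i$. Take $y_i=x_j-x_i$ and all the other components of $y$ equal to zero. The radii are equal and $D$ is convex, so ball $i$ meets no wall on this path, and $q[\cdot]$ is continuous at $y$. By the claim $q[y]\in Q$. But in $q[y]$ the balls $i$ and $j$ coincide. $\Box$

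\medskip

In the plane there is no room for two clusters.

\begin{theorem}\label{main2}
Consider $N\geq2$ hard discs with arbitrary masses and radii in a convex polygon. For $\mu$-almost every $z$ there is only one cluster, $\cN(z)=\R v$, and the flow has $2N-1$ positive and $2N-1$ negative Lyapunov exponents. Up to a null set, the phase space is the union of at most countably many ergodic components, each of positive measure and positive entropy.
\end{theorem}

{\em Proof.} By Theorem \ref{main1} and Proposition \ref{criterion}, we only need to exclude two clusters $C,C'$ that sweep disjoint regions.

First, for almost every orbit, the inner normals of the sides hit by a cluster are not contained in a closed half-plane. Indeed, for each set of sides whose normals are so contained, fix a nonzero $\xi\in\R^2$ having nonnegative product with all these normals. If a cluster hits only these sides, the component along $\xi$ of its momentum never decreases. The same component of its centre of mass is then a convex and bounded function on $\R$, hence constant. So the initial momentum of the cluster is orthogonal to $\xi$. There are finitely many sets of sides and of discs, so this is a null condition.

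Choose, on each side hit by $C$, one point where $C$ touches it, and do the same for $C'$. Any two of the points of $C$ are joined by a path in $D$ made of trajectories of centres and of radii ending at points of collision. A point $p$ of such a path is interior to a disc of $C$ at some time, or is the point of tangency of two discs of $C$, or is the point of tangency of a disc of $C$ with a side. In each case, a closed disc contained in $D$ and containing $p$ must overlap one of these discs of $C$. Hence the paths of $C$ do not meet the paths of $C'$.

It follows that the chosen points of $C$ and those of $C'$ are distinct and do not alternate on $\partial D$. So they lie in two disjoint arcs. The normal turns by $2\pi$ along $\partial D$, so along one of the two arcs it turns by at most $\pi$. The normals of that arc lie in a closed half-plane, a contradiction. $\Box$

\begin{corollary}
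(a) For $N\geq2$ discs in a convex polygon, every Lipschitz first integral is locally constant on the interior of the energy surface.

(b) Two or three balls of equal radii and arbitrary masses, in a convex polytope of any dimension $d\geq2$, form a completely hyperbolic system.

(c) For any $N\geq2$ and $d\geq2$, suppose that along some finite nonsingular orbit segment the collisions connect all the balls. Then the gas has a completely hyperbolic ergodic component of positive measure.
\end{corollary}

{\em Proof.} (a) A first integral is almost everywhere constant on each ergodic component, and the gradient of a Lipschitz function vanishes almost everywhere on each of its level sets. (b) By Theorem \ref{main1}(c) there is only one cluster. (c) The hypothesis persists on an open set of initial conditions, and we apply Theorem \ref{main1}(a) and Proposition \ref{criterion}. $\Box$

\medskip

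Let us return to the question of the introduction. One disc in a convex polygon has at most linear infinitesimal sensitivity in every direction. With two or more discs, along almost every orbit, every infinitesimal perturbation transversal to the flow grows exponentially in the future or in the past. Each ergodic component has positive entropy. So by Brudno's theorem \cite{Br}, applied to the coding by a suitable finite partition, the information content of its typical orbits grows linearly. No intermediate behaviour occurs on a set of positive measure.

Two problems remain open. The first is to show that each connected component of the phase space is a single ergodic component. The second is to exclude, for $d\geq3$, clusters that keep to disjoint regions. The argument of Theorem \ref{main2} is topological and has no analogue in space, but by Theorem \ref{main1} this is the only remaining obstruction to complete hyperbolicity.

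\begin{thebibliography}{99}
\bibitem{BT} P. B\'alint, S. Troubetzkoy, \emph{Ergodicity of two hard balls in integrable polygons}, Nonlinearity 17 (2004), 2069--2090.
\bibitem{Br} A. A. Brudno, \emph{Entropy and the complexity of the trajectories of a dynamical system}, Trans. Moscow Math. Soc. 44 (1983), 127--151.
\bibitem{BLPS} L. Bunimovich, C. Liverani, A. Pellegrinotti, Yu. Suhov, \emph{Ergodic systems of $n$ balls in a billiard table}, Comm. Math. Phys. 146 (1992), 357--396.
\bibitem{FM} G. Forni, N. Moll, \emph{Cohomological equation for geodesic flows on flat surfaces}, preprint.
\bibitem{G} S. Galatolo, \emph{Information, initial condition sensitivity and dimension in weakly chaotic dynamical systems}, arXiv preprint (2001).
\bibitem{GK} V. Guillemin, D. Kazhdan, \emph{Some inverse spectral results for negatively curved 2-manifolds}, Topology 19 (1980), 301--312.
\bibitem{KS} A. Katok, J.-M. Strelcyn, with F. Ledrappier and F. Przytycki, \emph{Invariant manifolds, entropy and billiards; smooth maps with singularities}, Lecture Notes in Math. 1222, Springer (1986).
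\bibitem{KSS} A. Kr\'amli, N. Sim\'anyi, D. Sz\'asz, \emph{A ``transversal'' fundamental theorem for semi-dispersing billiards}, Comm. Math. Phys. 129 (1990), 535--560.
\bibitem{O} OpenAI, \emph{Ergodicity of triangular billiards with an irrational angle}, preprint (2026), github.com/openai/math.
\bibitem{RRW} F. Rodriguez Hertz, J. Rodriguez Hertz, W. Wu, \emph{Ergodicity of the geodesic flow on nonpositively curved surfaces}, arXiv:2610.27697.
\bibitem{S1} N. Sim\'anyi, \emph{Ergodicity of hard spheres in a box}, Ergodic Theory Dynam. Systems 19 (1999), 741--766.
\bibitem{S2} N. Sim\'anyi, \emph{The complete hyperbolicity of cylindric billiards}, Ergodic Theory Dynam. Systems 22 (2002), 281--302.
\bibitem{S3} N. Sim\'anyi, \emph{Singularities and non-hyperbolic manifolds do not coincide}, Nonlinearity 26 (2013), 1703--1717.
\bibitem{SS} N. Sim\'anyi, D. Sz\'asz, \emph{Hard ball systems are completely hyperbolic}, Ann. of Math. 149 (1999), 35--96.
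\bibitem{Si} Ya. G. Sinai, \emph{Dynamical systems with elastic reflections}, Russian Math. Surveys 25 (1970), 137--189.
\bibitem{SC} Ya. G. Sinai, N. I. Chernov, \emph{Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls}, Russian Math. Surveys 42 (1987), 181--207.
\bibitem{Sm} G. Smirnov, \emph{First integrals of dense hard-ball gases}, arXiv:2608.29694.
\bibitem{W} M. Wojtkowski, \emph{Invariant families of cones and Lyapunov exponents}, Ergodic Theory Dynam. Systems 5 (1985), 145--161.
\end{thebibliography}

\end{document}
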